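\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{deff}{Definition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lom}{\mathcal{L}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Temperature profile of the Toda chain]{The flat temperature profile of the Toda chain\\ between weakly coupled heat baths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Toda chain of $N$ particles with free ends. Its first and last particles are coupled, with friction $\gamma$, to Langevin baths at arbitrary temperatures $T_L$ and $T_R$, and there is no noise in the bulk. The stationary temperature profile of an integrable chain is expected to be flat. This is classical for the harmonic chain, while for the Toda chain the evidence has been numerical. We prove flatness in the limit of weak coupling, uniformly in the length. As $N\to\infty$ and $\gamma\to0$, with no relation between the two, every macroscopic segment acquires the kinetic temperature $(T_L+T_R)/2$, and its length and Lax spectrum converge to their thermal values. In particular, the thermodynamic limit may be taken first.

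We also show that for small $\gamma$ the steady state exists and is unique, and that all moments of the energy per particle are bounded independently of $N$. One step of the proof adapts the way in which Hening and Nguyen identify the first moments of the invariant measures of stochastic food chains.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
If the two ends of a conductor are kept at different temperatures, what temperature does one measure in between? The question is hard when the conductor obeys Newton's equations and feels the reservoirs only at its ends; see \cite{BLR}. The steady state is not explicit, and the usual constructions of it \cite{EPR,RT,CEHR} give no control as the chain becomes long.

In this paper we study the Toda chain. Its state consists of the momenta $p_1,\dots,p_N$ and the stretches $r_j=q_{j+1}-q_j$, $1\le j<N$. For a fixed $P>0$ the energy is
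\[
H=\sum_{j=1}^N\frac{p_j^2}2+\sum_{j=1}^{N-1}(a_j+Pr_j),\qquad a_j:=e^{-r_j}.
\]
This is the Toda potential with free ends, or equivalently an exponential chain compressed by the force $P$. Put $a_0=a_N=P$, $T_1=T_L$ and $T_N=T_R$. The equations of motion are
\begin{equation}\label{e:sde}
\begin{split}
dr_j&=(p_{j+1}-p_j)\,dt,\\
dp_j&=(a_{j-1}-a_j)\,dt+\mathbf 1_{\{j=1,N\}}\bigl(-\gamma p_j\,dt+\sqrt{2\gamma T_j}\,dB_j\bigr),
\end{split}
\end{equation}
where $B_1,B_N$ are independent Brownian motions. We write $\av{\cdot}$ for the expectation in the steady state, call $\av{p_j^2}$ the \textit{temperature} at site $j$, and set
\[
T:=\frac{T_L+T_R}2 .
\]

In a material that obeys Fourier's law, the resistance of the bulk eventually exceeds that of the contacts, however small $\gamma$ is. The profile of a long sample then runs all the way from $T_L$ to $T_R$. Rieder, Lebowitz and Lieb \cite{RLL} solved the harmonic chain and found instead that the bulk temperature is constant and equal to $T$. A flat profile is now regarded as one of the signatures of integrability, next to ballistic transport \cite{T79,Z02,DKLS,LLP}. As recalled in \cite{DKLS}, it is understood for harmonic crystals and hard rods, and it is seen in simulations of the Toda lattice. We know of no proof for the Toda chain in any regime in which $N\to\infty$ is taken first.

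When $T_L=T_R=T$ the steady state is the Gibbs measure. All coordinates are then independent, $p_j$ is centered normal with variance $T$, and $a_j$ is gamma distributed with shape $P/T$ and scale $T$. Let $\bar r_T$ be the mean of $r_j$ under this measure.

\begin{deff}
The \textbf{Lax matrix} $L$ is the symmetric tridiagonal matrix with $L_{jj}=p_j$ and $L_{j,j+1}=\sqrt{a_j}$. For a segment $I$ of consecutive sites, let $L_I$ be the restriction of $L$ to $I$, and let $\ell_I$ be the sum of the stretches of the bonds inside $I$. The \textbf{density of states} and the \textbf{rescaled length} of $I$ are
\[
Q_I:=\frac1N\sum_{\lambda\in\operatorname{spec}L_I}\delta_\lambda,\qquad x_I:=\frac{\ell_I}N .
\]
The \textbf{thermal density of states} $\varrho_T$ is the limit of $Q_{[1,N]}$ under the Gibbs measure.
\end{deff}
The moments of $Q_I$ measure how much of each conserved quantity of the Toda lattice is stored in $I$. Our main result is the following.

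\begin{thm}\label{t:main}
Let $P,T_L,T_R>0$.
\begin{itemize}
\item[(i)] There is $\gamma_0>0$ such that for $N\ge3$ and $0<\gamma\le\gamma_0$ the system \eqref{e:sde} has a unique invariant probability measure. For every $m\geq1$,
\[
\sup_{N\ge3}\ \sup_{0<\gamma\le\gamma_0}\av{|H/N|^m}<\infty .
\]
\item[(ii)] Let $s\in(0,1]$ and $I=[1,\lfloor sN\rfloor]$. Along any sequence with $N\to\infty$ and $\gamma\to0$ we have, in probability, $Q_I\to s\varrho_T$ weakly and $x_I\to s\bar r_T$.
\item[(iii)] Along any such sequence the temperature profile becomes flat:
\[
\Delta(N,\gamma):=\max_{1\le k\le N}\Bigl|\frac1N\sum_{j=1}^k\bigl(\av{p_j^2}-T\bigr)\Bigr|\longrightarrow0 .
\]
In particular $\lim_{\gamma\to0}\limsup_{N\to\infty}\Delta(N,\gamma)=0$.
\end{itemize}
\end{thm}

\begin{rmk}
The order of the limits in the last formula is the one that separates a flat profile from Fourier's law. Neither the temperatures nor their difference are assumed small, so the chain is not close to a harmonic one. We do not prove that $\Delta(N,\gamma)\to0$ at a fixed value of $\gamma$.
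\end{rmk}

One step of our proof comes from population dynamics. Hening and Nguyen \cite{HN} use the fact that the per-capita growth rates in a Lotka--Volterra food chain are affine. Since the log-densities have no drift at stationarity, the first moments of an unknown invariant measure solve a closed tridiagonal linear system. The Toda forces obey equations of the same form, $\dot a_j=a_j(p_j-p_{j+1})$. For the $a_j$ this mechanism gives the mean forces. For the powers of the resolvent of $L$ at an end of the chain we obtain a second tridiagonal system, which determines the boundary fluxes. Finally, the ratio of the two end components of an eigenvector of $L$ also has an affine per-capita growth rate, as in Moser's solution of the open chain \cite{M75}. This carries the information from the ends into the bulk.

The picture behind the last step is that of generalized hydrodynamics \cite{S20,D19}, and in particular the change of coordinates of \cite{DSY}. Aggarwal \cite{A25} and Aggarwal and Nicoletti \cite{AN1,AN2} have made much of this picture rigorous for the isolated lattice with prescribed random initial data. Here the law of the state is the unknown, and we cannot assume independence or localization of eigenvectors. For boundary-driven chains, estimates that are uniform in $N$ were obtained by Lu \cite{Lu} in a weakly anharmonic regime. The existence theorems in \cite{CEHR} require potentials that are homogeneous at infinity and do not cover \eqref{e:sde}.

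\section{Mathematical framework}
The index $b$ always ranges over $\{1,N\}$, and $\partial_b=\partial/\partial p_b$. The generator of \eqref{e:sde} is
\[
\Lom=\Ham+\gamma\sum_b(T_b\partial_b^2-p_b\partial_b),\qquad
\Ham=\sum_j(p_{j+1}-p_j)\partial_{r_j}+\sum_j(a_{j-1}-a_j)\partial_{p_j}.
\]
We write $\mu(f)=\int f\,d\mu$, and we drop the subscript $I$ when $I=[1,N]$. Let
\[
e:=\frac{\tr L^2}N,\qquad h:=\frac HN+c_*=\frac e2+Px+c_*,\qquad \beta:=p_1^2+p_N^2+a_1+a_{N-1}.
\]
We choose the constant $c_*$ so that $h\ge1$ and $e+N^{-1}\sum_j|r_j|\le Ch$. The function $h$ has compact sublevel sets and $\Ham h=0$. Constants never depend on $N$ or $\gamma$.

Let $I=[j+1,j']$. We denote by $w_I^-$ and $w_I^+$ the spectral measures of $L_I$ at its first and last site. Note that $w^-(\lambda^2)+w^+(\lambda^2)=\beta$. Under $\Ham$ the matrix $L_I$ follows its own isospectral Toda flow \cite{F74}, to which are added the forces $a_j$ and $-a_{j'}$ on its two ends. Hence
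\begin{equation}\label{e:cons}
\Ham\tr g(L_I)=a_j\,w_I^-(g')-a_{j'}\,w_I^+(g').
\end{equation}
Suppose $|I|\ge2$. The eigenvalues $\lambda_k$ of $L_I$ are simple and the eigenvectors $\psi_k$ do not vanish at the ends. Define the smooth functions
\[
\theta_k:=\log\Bigl|\frac{\psi_k(j')}{\psi_k(j+1)}\Bigr|,\qquad V_I(f):=\sum_kf(\lambda_k)\theta_k .
\]
Let $\mu_l^-$ and $\mu_l^+$ be the eigenvalues of $L_I$ with its first, respectively last, site removed, and put
\begin{equation}\label{e:D}
D_I^\pm(f):=\int\Bigl[f'(\lambda)\Bigl(\frac{\ell_I}2+\sum_l\log|\lambda-\mu_l^\pm|\Bigr)+\sum_l\frac{f(\lambda)-f(\mu_l^\pm)}{\lambda-\mu_l^\pm}\Bigr]w_I^\pm(d\lambda).
\end{equation}
We show in Section \ref{s:scat} that $\partial_{p_{j+1}}V_I(f)=-D_I^-(f)$, $\partial_{p_{j'}}V_I(f)=D_I^+(f)$ and
\begin{equation}\label{e:vir}
\Ham V_I(f)=\tr\Bigl[\Bigl(L_I-\frac{p_{j+1}+p_{j'}}2\Bigr)f(L_I)\Bigr]-a_jD_I^-(f)-a_{j'}D_I^+(f).
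\end{equation}
We also show that the round bracket in \eqref{e:D} equals $\pm\theta_k$ at $\lambda=\lambda_k$, and that
\begin{equation}\label{e:theta}
|\theta_k|\le\frac{\ell_I}2+|I|\log(1+|\lambda_k|)+\sum_l\log(1+|\lambda_l|).
\end{equation}

For $0<\eta\le1$ the \textit{Lyapunov exponent} of the segment is
\[
\Gamma_I^\eta(\lambda):=\frac{x_I}2+\int\log|\lambda+\ii\eta-\mu|\,Q_I(d\mu).
\]
By Cramer's rule the corner entry of $(\lambda+\ii\eta-L_I)^{-1}$ has modulus $\exp(-N\Gamma_I^\eta(\lambda))$. Therefore
\begin{equation}\label{e:pos}
\Gamma_I^\eta(\lambda)\ge N^{-1}\log\eta .
\end{equation}

Finally, let $\sigma$ be the spectral measure at the first site of the infinite Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt{P+nT}$, $n\ge1$. This is the associated Hermite measure, and the following is known \cite{AW,DS}. Let $\Phi(z)=\int_0^\infty t^{P/T-1}\exp(\ii zt-Tt^2/2)\,dt$. This entire function has no zeros in the closed upper half-plane, and
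\[
\int\frac{\sigma(d\lambda)}{z-\lambda}=-\frac{T\Phi'(z)}{P\Phi(z)},\qquad \sigma(d\lambda)=\mathrm{const}\cdot\frac{\exp(-\lambda^2/2T)}{|\Phi(\lambda)|^2}\,d\lambda .
\]
Thus $\sigma$ has Gaussian tails, is determined by its moments, and has a bounded positive analytic density, which we also call $\sigma$. Set
\[
\omega:=\frac{2P}T\sigma,\qquad v:=-T\frac{\sigma'}\sigma .
\]
The zeros of $v$ are isolated, and the two formulas above give
\begin{equation}\label{e:v}
\lambda-2P\re\int\frac{\sigma(d\mu)}{\lambda+\ii\eta-\mu}\longrightarrow v(\lambda)\quad\text{locally uniformly as }\eta\to0.
\end{equation}

\section{Proofs}\label{s:proof}

\begin{lm}\label{l:lyap}
There is $\gamma_0>0$ such that for $m\geq1$, $N\ge3$ and $\gamma\le\gamma_0$ one can find a smooth function $\mathcal V$ with compact sublevel sets and
\[
\Lom\mathcal V\le-c\,h^{m+1}+C_m(1+\beta)\mathbf 1_{\{h\le C_m\}}.
\]
\end{lm}
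\begin{proof}
Let $\gamma\le\gamma_0:=\eps^2$, where $\eps\in(0,1)$ is chosen at the end. Constants $C_\eps$ may depend on $\eps$ and $m$. The others depend on neither.

We first control the length. Let $f(\lambda)=\eps^{-1}\arctan(\eps\lambda)$, $S_j=\tr f(L_{[1,j]})$, $S_0=0$ and $Z_1=-N^{-1}\sum_{j<N}r_jS_j$. By \eqref{e:cons},
\[
\Lom(r_jS_j)=(p_{j+1}-p_j)S_j-r_ja_jw^+_{[1,j]}(f')+r_j(P-\gamma p_1+\gamma T_L\partial_1)w^-_{[1,j]}(f').
\]
We have $0\le1-f'\le\eps^2\lambda^2$. Moreover $f'(\lambda)=\re\frac z{z-\lambda}$ with $z=\ii/\eps$, and the derivative in $p_1$ of the $(1,1)$ entry of a resolvent is its square. Hence $|\partial_1w^-_{[1,j]}(f')|\le\eps$, and the last term is $r_j(P+O(\eps^2(1+\beta)))$. In the second term $r_ja_j\le1$. The first terms add up to $\sum_{j<N}(p_N-p_j)(S_j-S_{j-1})$, and $|S_j-S_{j-1}|\le\|f\|_\infty$ by interlacing. As a result
\begin{equation}\label{e:Z1}
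\Lom Z_1\le-Px+C\eps^2h(1+\beta)+C_\eps\sqrt h\,(1+\beta).
\end{equation}

Next we control $e$. Let $V=V(\mathrm{id})$ and $y=1+x^++\log(1+e)$. By \eqref{e:theta}, $|\theta_k|\le CNy(1+|\lambda_k|)^{1/2}$. Lemma \ref{l:scat} then gives
\[
|V|\le CN^2h^{7/4},\quad|\partial_bV|\le CNy(1+\beta)^{1/4},\quad|\partial_{r_1}V|+|\partial_{r_{N-1}}V|\le CN\bigl(\sqrt h+y(1+\beta)^{3/4}\bigr).
\]
Let $\tilde V$ be the convolution of $V$, in the variables $(p_1,p_N)$, with a smooth probability density on $[-1,1]^2$. A translation by $(\xi,\xi')\in[-1,1]^2$ changes $h$, $y$ and $1+\beta$ by bounded factors, so both $\partial_b\tilde V$ and $\partial_b^2\tilde V$ obey the bound for $\partial_bV$. The translation commutes with $\mathcal A=\Ham-P\partial_1+P\partial_N$ up to the operator $\xi\partial_{r_1}-\xi'\partial_{r_{N-1}}$. By \eqref{e:vir}, $\mathcal AV=\tr L^2-\frac12(p_1+p_N)\tr L$. Hence $Z_2=-\tilde V/N$ satisfies
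\begin{equation}\label{e:Z2}
\Lom Z_2\le-e/2+Cy(1+\beta)^{3/4}+C\sqrt h\,(1+\beta).
\end{equation}

Put $Z=Z_1+\eps Z_2$. We use $(1+\beta)^{3/4}\le\eps^{-3/4}+\eps^{1/4}(1+\beta)$ and $x^-\le\log(1+e)$. For small $\eps$ the resulting term $C\eps^{1/4}x^+$ is absorbed by $-Px^+/2$, and \eqref{e:Z1}, \eqref{e:Z2} yield
\[
\Lom Z\le-c\eps h+C_1\eps^{5/4}h(1+\beta)+C_\eps\sqrt h\,(1+\beta).
\]
Also $|Z|\le C_\eps Nh^{7/4}$ and $|\partial_bZ|\le Ch(1+\beta)^{1/4}$.

To dominate $\beta$ we use $U=\frac{2N}{\gamma(m+2)}h^{m+2}+(p_1-p_N)h^{m+1}$. Since $\Lom h=\gamma N^{-1}\sum_b(T_b-p_b^2)$, $\partial_bh=p_b/N$ and $|p_b|\le C\sqrt{Nh}$, we find
\[
\Lom U\le(C-\beta)h^{m+1}+C_\eps h^{m+1/2}(1+\beta).
\]
The function $\mathcal V=h^mZ+(C_1+1)\eps^{5/4}U$ tends to infinity with $h$, and
\[
\Lom\mathcal V\le(-c\eps+C\eps^{5/4})h^{m+1}-\eps^{5/4}\beta h^{m+1}+C_\eps h^{m+3/4}(1+\beta).
\]
It remains to fix $\eps$ so small that the first coefficient is negative.
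\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (i)]
There is no explosion because $\Lom h\le C$. Successive brackets of $\partial_1$ with the drift produce $\partial_{r_1},\partial_{p_2},\partial_{r_2},\dots$, since $a_j>0$. By H\"ormander's theorem the process is strong Feller and its invariant measures have smooth densities. Lemma \ref{l:lyap} and the Krylov--Bogoliubov argument give an invariant probability measure.

If the noise is switched off then $H$ decreases, and $p_1\equiv0$ forces $a_1\equiv P$, $p_2\equiv0$, and so on. By LaSalle's principle and the support theorem, the minimum of $H$ lies in the support of every invariant measure. Distinct ergodic measures of a strong Feller process have disjoint supports, so the invariant measure is unique.

By \cite[Theorem 4.3]{MT}, a drift inequality as in Lemma \ref{l:lyap} implies $c\av{h^{m+1}}\le C_m\av{(1+\beta)\mathbf 1_{\{h\le C_m\}}}$. Thus all moments are finite, and we can use $\av{\Lom r_j}=\av{\Lom p_j}=\av{\Lom H}=0$. As in \cite{HN}, this is a closed linear system. Its solution is
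\begin{equation}\label{e:first}
\av{p_j}=0,\qquad\av{a_j}=P,\qquad\av{p_1^2}+\av{p_N^2}=2T .
\end{equation}
Hence $\av\beta=2T+2P$, and the bound on $\av{h^{m+1}}$ is uniform.
\end{proof}

Let $\rho$ be the density of the steady state, and let $\mathcal I_b=\int(\partial_b\rho)^2/\rho$. The first claim below is the usual entropy balance, see for instance \cite{BO}. The last one is a Wegner estimate obtained by spectral averaging \cite{W81,SW}.

\begin{lm}\label{l:fisher}
We have $T_L\mathcal I_1+T_R\mathcal I_N\le2$. If $F$ is smooth and $F,\Ham F,\partial_bF$ grow at most like a power of $h$, then
\begin{equation}\label{e:weak}
|\av{\Ham F}|\le C\gamma\sum_b\av{|\partial_bF|^2}^{1/2}.
\end{equation}
For every function $\kappa\ge0$, the whole chain satisfies
\begin{equation}\label{e:wegner}
\Bigl\langle\frac1N\sum_l\int\kappa(\lambda-\mu_l^\pm)\,w^\pm(d\lambda)\Bigr\rangle\le C\int\kappa(t)\,dt .
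\end{equation}
\end{lm}
\begin{proof}
Let $\phi$ be smooth with $\phi(0)=\phi'(0)=0$ and $0\le\phi''(t)\le1/t$, and let $\phi''$ have compact support in $(0,\infty)$. From $\Lom^*\rho=0$ we get
\[
\Lom^*\phi(\rho)=\gamma\sum_bT_b\phi''(\rho)(\partial_b\rho)^2-2\gamma\bigl(\rho\phi'(\rho)-\phi(\rho)\bigr),
\]
and $0\le\rho\phi'(\rho)-\phi(\rho)\le\rho$. Integrate against a cutoff function of $h/R$ and let $R\to\infty$. The left side tends to zero, because $\phi(\rho)\le C_\phi\rho$ and $\Lom$ applied to the cutoff is $O((1+\beta)/R)$. Letting $\phi''(t)\uparrow1/t$ proves the first claim.

For compactly supported $F$, an integration by parts in $\av{\Lom F}=0$ gives $\av{\Ham F}=\gamma\sum_b\int(T_b\partial_b\rho+p_b\rho)\partial_bF$. This implies \eqref{e:weak}, and the general case follows by the same cutoff.

Now fix all coordinates except $p_1$. The $\mu_l^-$ do not depend on $p_1$, and $\partial_1\lambda_k=\psi_k(1)^2$. As $p_1$ runs through $\R$, the $\lambda_k$ run once through the components of $\R\setminus\{\mu_l^-\}$. Hence $\int w^-(d\lambda)\,dp_1=d\lambda$. Since $\sup_{p_1}\rho\le\int|\partial_1\rho|\,dp_1$ and $\int|\partial_1\rho|\le\mathcal I_1^{1/2}$, we obtain \eqref{e:wegner}. The other end is symmetric.
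\end{proof}

From now on we fix a sequence along which $N\to\infty$ and $\gamma\to0$. For $\im z>0$ let $G=(z-L)^{-1}_{11}$ and $G_{1N}=(z-L)^{-1}_{1N}$. By Lemma \ref{l:res},
\begin{equation}\label{e:ric}
\Ham G=1-(z-p_1)G+PG^2-PG_{1N}^2,
\end{equation}
and $G_{1N}\to0$ boundedly and in probability. The same equation, with the opposite overall sign, holds at the right end.

\begin{lm}\label{l:maxwell}
We have $\int(\partial_b\rho+p_b\rho/T)^2/\rho\to0$ for $b=1,N$.
\end{lm}
\begin{proof}
Since $\av\beta$ is bounded, we may assume that $(p_1,w^-)$ and $(p_N,w^+)$ converge in law, to $(\hat p_1,\hat w_1)$ and $(\hat p_N,\hat w_N)$. The random probability measure $\hat w_b$ has mean $\hat p_b$, and its second moment is integrable. Let $\hat G$ be its Stieltjes transform. By \eqref{e:weak} and \eqref{e:ric}, $\av{(z-\hat p_b)\hat G-1}=P\av{\hat G^2}$. Multiply by $z^2$ and let $z\to\ii\infty$. Because
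\[
z^2\bigl((z-\hat p_b)\hat G-1\bigr)=\int\frac z{z-\lambda}\,\lambda(\lambda-\hat p_b)\,\hat w_b(d\lambda),
\]
dominated convergence gives $\av{\hat w_b(\lambda^2)}=\av{\hat p_b^2}+P$. On the other hand, \eqref{e:cons} and \eqref{e:weak} with $F=\tr g(L)$, $g'\in C_c^\infty$, show that $\av{\hat w_1}=\av{\hat w_N}$. Therefore $\av{\hat p_1^2}=\av{\hat p_N^2}=:\hat T$.

Applying $|\av{\phi'(p_b)}|^2\le\mathcal I_b\av{\phi(p_b)^2}$ to bounded approximations $\phi$ of the identity, we get $\hat T\liminf\mathcal I_b\ge1$. Lemma \ref{l:fisher} then forces $\hat T\ge T$, while \eqref{e:first} and Fatou's lemma force $\hat T\le T$. So all these inequalities are equalities, $\mathcal I_b\to1/T$ and $\av{p_b^2}\to T$. The integral in the statement equals $\mathcal I_b-2/T+\av{p_b^2}/T^2$.
\end{proof}

Fix $R\ge1$ and let $\chi=\chi_0(h/R)$, where $\chi_0\in C_c^\infty(\R;[0,1])$ equals $1$ on $[0,1]$. Write $\E F=\av{\chi F}$. Up to the end of the proof of part (ii), pointwise bounds are meant on the support of $\chi$, and constants may depend on $R$. On this set all eigenvalues are $O(\sqrt N)$. By interlacing, removing a site or cutting a bond therefore changes $Q_I(g)$ by $O(N^{-1/2}\|g'\|_\infty)$. We use this without further comment.

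\begin{deff}
Put $\dot M:=N\Ham M$. A sequence of smooth functions $M$ is \textbf{slow} if $M$, $N\partial_bM$ and $\E|\dot M|$ are bounded. We write $F\doteq F'$ if $\E[M(F-F')]\to0$ for every slow $M$.
\end{deff}

Products and smooth functions of slow sequences are slow. Since $\Ham\chi=0$ and $|\partial_b\chi|\le C|p_b|/N$, applying \eqref{e:weak} to $N\chi M$ and to $\chi MF$ gives two rules:
\begin{align}
\E\dot M\to0&\quad\text{if $M$ is slow},\label{e:R1}\\
\Ham F\doteq0&\quad\text{if $\sup|F|=o(N)$ and $\partial_bF$ is bounded}.\label{e:R2}
\end{align}

\begin{lm}\label{l:ends}
We have $p_b\doteq0$, and $w^\pm(\psi)\doteq\sigma(\psi)$ for all $\psi\in C_0(\R)$.
\end{lm}
\begin{proof}
Let $M$ be slow. After adding a constant we may assume $M\ge0$. Lemma \ref{l:maxwell} and $\partial_1G=G^2$ give
\[
\E[Mp_1G^n]=T\av{\partial_1(\chi MG^n)}+o(1)=nT\,\E[MG^{n+1}]+o(1).
\]
The case $n=0$ is the first claim. Pass to a subsequence along which the limits $g_n(z)=\lim\E[MG^n]$ exist. By \eqref{e:R2} we have $\Ham G^n\doteq0$, so \eqref{e:ric} yields the closed tridiagonal system
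\[
g_{n-1}-zg_n+(P+nT)g_{n+1}=0,\qquad n\ge1 .
\]
Solve the first $m$ equations for $g_1$ in terms of $g_0$ and $g_{m+1}$. Their matrix is $z-\mathcal J$, where $\mathcal J$ is diagonally similar to the $m\times m$ corner of the Jacobi matrix of $\sigma$. Since $|g_{m+1}|\le C(\im z)^{-m-1}$, we get
\[
g_1=g_0\,(z-\mathcal J)^{-1}_{11}+O(|z|^{-2m-1})\qquad\text{as }z\to\ii\infty.
\]
Thus $g_1$ has the same asymptotic expansion, to all orders, as the Stieltjes transform of $g_0\sigma$. But $g_1$ is the Stieltjes transform of the positive measure $\lim\E[Mw^-]$, and the coefficients of such an expansion are the moments of the measure \cite[Theorem 3.2.1]{Akh}. So this measure is $g_0\sigma$. The right end is treated in the same way.
\end{proof}

We now cut the chain into $K$ macroscopic blocks. The function $F=\sum_j(q_j-\frac{q_1+q_N}2)p_j$ has $|\partial_bF|=|\ell|/2$ and
\[
\Ham F=\sum_jp_j^2-\frac{p_1+p_N}2\sum_jp_j+\sum_ja_jr_j-P\ell .
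\]
By \eqref{e:weak} and part (i), $\sum_j\av{a_j\log(1+a_j)}\le CN$. Hence we can choose integers $j_i\in[(i-\frac12)N/K,\,iN/K]$, $0<i<K$, with
\begin{equation}\label{e:cuts}
\sum_{0<i<K}\bigl\langle p_{j_i}^2+p_{j_i+1}^2+|r_{j_i}|+a_{j_i}\log(1+a_{j_i})\bigr\rangle\le CK .
\end{equation}
Let $j_0=0$, $j_K=N$ and $I_i=[j_{i-1}+1,j_i]$. The \textit{flux} and the \textit{velocity} at the $i$th cut are
\[
\nu_i:=a_{j_i}w^+_{I_i},\quad u_i:=p_{j_i}\quad(0<i<K),\qquad\nu_0=\nu_K:=P\sigma,\quad u_0=u_K:=0 .
\]
We will let first $N\to\infty$, then $K\to\infty$ and then $\eta\to0$. Constants $C$ do not depend on $K$ or $\eta$, and constants $C_\eta$ do not depend on $K$.

\begin{lm}\label{l:match}
For $0<i<K$ and $\psi\in C_0(\R)$ we have $p_{j_i+1}\doteq u_i$ and $a_{j_i}w^-_{I_{i+1}}(\psi)\doteq\nu_i(\psi)$.
\end{lm}
\begin{proof}
For the first claim apply \eqref{e:R2} to $\sqrt N\tanh(r_{j_i}/\sqrt N)$ and use \eqref{e:cuts}. For the second we may assume that $\psi=g'\in C_c^\infty$. Let $I=I_i\cup I_{i+1}$. The function $F=\tr g(L_I)-\tr g(L_{I_i})-\tr g(L_{I_{i+1}})$ is bounded, by interlacing. By \eqref{e:cons},
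\[
\Ham F=\nu_i(\psi)-a_{j_i}w^-_{I_{i+1}}(\psi)+a_{j_{i-1}}(w_I^--w^-_{I_i})(\psi)-a_{j_{i+1}}(w_I^+-w^+_{I_{i+1}})(\psi).
\]
The functions $(z-\lambda)^{-1}$, $z\notin\R$, span a dense subspace of $C_0(\R)$. So Lemma \ref{l:res} and \eqref{e:first} show that the last two terms tend to zero in mean. Now apply \eqref{e:R2}.
\end{proof}

Lemmas \ref{l:ends} and \ref{l:match} remain true for a random test function $\psi$, provided that it takes values in a fixed compact subset of $C_0(\R)$ and that $\psi(\lambda)$ is slow for each $\lambda$. Indeed, linear interpolation approximates such a $\psi$ uniformly by finite sums of deterministic functions with slow coefficients, and $\av{a_j}=P$. Set
\[
Q_i:=Q_{I_i},\qquad V_i:=N^{-2}V_{I_i},\qquad\Lambda_i:=\Gamma_{I_i}^\eta,\qquad\Gamma_i:=\Lambda_1+\dots+\Lambda_i,\qquad\Gamma_0:=0 .
\]
By \eqref{e:cons}--\eqref{e:theta} and \eqref{e:cuts}, the following are slow: $x_{I_i}$, $Q_i(g)$ for bounded $g'$, $V_i(f)$ for $f'\in C_c^\infty$, and $\Gamma_i(\lambda)$ with its derivatives in $\lambda$. The bounds on $\Ham\Gamma_i(\lambda)$ and $\partial_b\Gamma_i(\lambda)$ are uniform in $\lambda$. It follows that all the test functions below, which are built from these quantities, are of the allowed kind.

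Define
\[
c_i(\lambda):=\lambda-u_i-2\re\int\frac{\nu_i(d\mu)}{\lambda+\ii\eta-\mu},\qquad\bar c_i:=\frac{c_{i-1}+c_i}2,\qquad\bar\nu_i:=\frac{\nu_{i-1}+\nu_i}2 .
\]
Then we have the following three relations, in which the dot does not act on $g$ or $\varphi$:
\begin{align}
\dot Q_i(g)&\doteq(\nu_{i-1}-\nu_i)(g'),\label{e:a}\\
2\dot\Gamma_i&\doteq c_0-c_i,\label{e:b}\\
\dot V_i(\varphi)&\doteq Q_i(\varphi\bar c_i)-2\bar\nu_i\bigl((\varphi\Lambda_i)'\bigr)+\Rem_i(\varphi).\label{e:c}
\end{align}
The first is \eqref{e:cons}. The second follows from the first and from $\dot x_{I_i}\doteq u_i-u_{i-1}$, and it may be integrated in $\lambda$ against the random measures that occur below. For the third, note that the summands in \eqref{e:D} add up to $\partial_\lambda[(\varphi(\lambda)-\varphi(\mu))\log|\lambda-\mu|]$. Replacing $\log|\lambda-\mu|$ by $\log|\lambda+\ii\eta-\mu|$ in \eqref{e:vir} produces the first two terms of \eqref{e:c}. The remainder is
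\begin{equation}\label{e:rem}
\Rem_i(\varphi)=\iint\Bigl[\varphi'(\lambda)\,k_\eta(\lambda-\mu)-\frac{\varphi(\lambda)-\varphi(\mu)}{\lambda-\mu}\,\tilde k_\eta(\lambda-\mu)\Bigr]\Pi_i(d\lambda,d\mu),
\end{equation}
where $k_\eta(t)=\frac12\log(1+\eta^2/t^2)$, $\tilde k_\eta(t)=\eta^2/(t^2+\eta^2)$ and
\[
\Pi_i=a_{j_{i-1}}w^-_{I_i}\otimes\frac1N\sum_l\delta_{\mu_l^-}+a_{j_i}w^+_{I_i}\otimes\frac1N\sum_l\delta_{\mu_l^+}.
\]
Here the $\mu_l^\pm$ belong to $I_i$. Both kernels are nonnegative and have integral $\pi\eta$.

The term $\Rem_i$ plays the role of the commutator of DiPerna and Lions \cite{DL}. We have no Wegner estimate in the bulk, so we import the one at the ends.

\begin{lm}\label{l:comm}
Let $J$ be a compact interval. There are random variables $\Xi\ge0$ with $\limsup_N\E\,\Xi\le C\eta$ such that, for all smooth $\varphi_1,\dots,\varphi_K$ supported in $J$,
\[
\sum_i|\Rem_i(\varphi_i)|\le\Xi\,\max_i\|\varphi_i'\|_\infty .
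\]
\end{lm}
\begin{proof}
Take a nondecreasing $f$ with $f'\in C_c^\infty$ and $f'=1$ on $J$. Let
\[
\Xi_1=\sum_i\iint\tilde k_\eta(\lambda-\mu)\,d\Pi_i,\qquad\Xi_2=\sum_i\iint f'(\lambda)k_\eta(\lambda-\mu)\,d\Pi_i .
\]
The inequality holds with $\Xi=\Xi_1+\Xi_2$, and we have to bound the two means.

Consider the interaction functional $M=\sum_{i<i'}(Q_i\otimes Q_{i'})(A)$ with $A(\lambda,\mu)=\arctan((\lambda-\mu)/\eta)$, in the spirit of Glimm \cite{G65}. Since $A$ is antisymmetric, \eqref{e:a} gives
\[
\dot M\doteq2\sum_i\bigl((P\sigma-\bar\nu_i)\otimes Q_i\bigr)(\partial_\lambda A).
\]
Here $\partial_\lambda A=\tilde k_\eta(\lambda-\mu)/\eta$. By \eqref{e:R1}, $\limsup_N\E\,\Xi_1\le2\pi P\|\sigma\|_\infty\eta$.

Next take $M=\sum_iQ_i\bigl(f\cdot(\Gamma_{i-1}+\Gamma_i)\bigr)$. By \eqref{e:a}, \eqref{e:b}, a summation by parts and \eqref{e:c},
\[
\dot M+\sum_i\dot V_i(f)\doteq\mathcal G+\sum_i\Rem_i(f),\qquad\mathcal G:=\sum_iQ_i(fc_0)-2P\sigma\bigl((f\Gamma_K)'\bigr).
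\]
By \eqref{e:R1}, $\E\sum_i\Rem_i(f)=-\E\mathcal G+o(1)$. Up to $o(1)$, the number $\E\mathcal G$ does not depend on $K$, by interlacing and \eqref{e:cuts}. For $K=1$ the estimate \eqref{e:wegner} gives $\E|\Rem_1(f)|\le C\eta$. Therefore $\limsup_N\E\sum_i\Rem_i(f)\le C\eta$ for every $K$. Finally, $\Xi_2\le\sum_i\Rem_i(f)+\|f'\|_\infty\Xi_1$ by \eqref{e:rem}.
\end{proof}

We now use $\Gamma_i(\lambda)$ as the position of an eigenvalue $\lambda$ of the $i$th block. In this coordinate the eigenvalues will turn out to be uniformly spread, with density $\omega(\lambda)$. For $F\in C_c(\R^2)$ put $F_i(\lambda)=F(\lambda,\Gamma_i(\lambda))$ and
\[
X(F):=\sum_iQ_i\Bigl(\frac{F_{i-1}+F_i}2\Bigr),\qquad Y(F):=\int\omega(\lambda)\int_0^{\Gamma_K(\lambda)}F(\lambda,y)\,dy\,d\lambda,\qquad\mathcal D:=X-Y.
\]
Note that $|\mathcal D(F)|\le C\|F\|_\infty$, with $C$ depending only on the support of $F$.

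\begin{lm}\label{l:transport}
If $F\in C_c(\{v\ne0\}\times\R)$, then $\lim_{\eta\to0}\limsup_{K\to\infty}\limsup_N\E[\mathcal D(F)^2]=0$.
\end{lm}
\begin{proof}
We may assume that $F$ is smooth and supported in $J\times\R$ for a compact interval $J$. Write $F_y=\partial_yF$. We first show that, in the same iterated limit,
\begin{equation}\label{e:claim}
\bigl|\E[\mathcal D(F)\,\mathcal D(vF_y)]\bigr|\to0 .
\end{equation}
Let $\varphi_i=\int_0^1F_y(\lambda,\Gamma_{i-1}+t\Lambda_i)\,dt$, so that $F_i-F_{i-1}=\varphi_i\Lambda_i$. The definitions of $\omega$ and $v$ give $P\sigma(F_0'-F_K')=-\frac12Y(vF_y)$. By \eqref{e:a}, \eqref{e:b} and a summation by parts,
\begin{equation}\label{e:X}
\dot X(F)\doteq-\tfrac12Y(vF_y)+\sum_i\bar\nu_i\bigl((\varphi_i\Lambda_i)'\bigr)+\frac14\sum_i\sum_{i'=i-1}^{i}Q_i\bigl((F_y)_{i'}(c_0-c_{i'})\bigr).
\end{equation}
Moreover $\dot Y(F)\doteq0$, because $c_K=c_0$.

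To estimate the discretization errors, set
\[
d_i=|x_{I_i}|+Q_i\bigl(1+\log(1+|\lambda|)\bigr),\qquad m_i=1+|u_i|+\nu_i(\R),\qquad\Err=\frac1K\sum_id_i(m_{i-1}+m_i).
\]
We have $\frac1{3K}\le Q_i(\R)\le\frac2K$ and $\sum_id_i\le C$. Separating the indices with $m_i>A$ and using \eqref{e:cuts}, we get $\E\Err\le CA/K+C/\log A$ for all $A\ge2$. Thus $\E\Err\to0$ as $K\to\infty$, uniformly in $N$.

On $J$ we have $|\Lambda_i|+|\Lambda_i'|\le C_\eta d_i$ and $|c_i|\le C_\eta m_i$. So the right side of \eqref{e:X} is bounded by $C_\eta K\Err$, and replacing $(F_y)_{i'}$ by $\varphi_i$ in its last sum costs at most $C_\eta\Err$. After this replacement the terms with $\bar c_i$ combine with the second sum as in \eqref{e:c}. We obtain
\begin{equation}\label{e:Ddot}
2\dot{\mathcal D}(F)\doteq\mathcal D(vF_y)+X\bigl((c_0-v)F_y\bigr)+\sum_i\Rem_i(\varphi_i)-\sum_i\dot V_i(\varphi_i)+O(C_\eta\Err).
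\end{equation}
Multiply by $\mathcal D(F)$ and apply $\E$. The left side tends to zero by \eqref{e:R1}. The second term on the right vanishes as $\eta\to0$, by \eqref{e:v}. Two terms remain.

For the third term we use the argument of Craig and Simon \cite{CS}. By \eqref{e:pos}, with $\sqrt\eta$ in place of $\eta$, we have $\sum_iQ_i([\lambda-\sqrt\eta,\lambda+\sqrt\eta])\le C/\log(1/\eta)$ for $\lambda\in J$, small $\eta$ and large $N$. Hence
\[
\eta\,|\Gamma_i'(\lambda)|\le\sum_{i'}\int\frac{\eta\,Q_{i'}(d\mu)}{|\lambda+\ii\eta-\mu|}\le\frac C{\log(1/\eta)} .
\]
The same bound holds for $\eta\|\varphi_i'\|_\infty$. Lemma \ref{l:comm} gives $\limsup_N\E\sum_i|\Rem_i(\varphi_i)|\le C/\log(1/\eta)$ for all $K$.

For the fourth term let $W=\sum_iV_i(\varphi_i)$, which is slow. By \eqref{e:R1} applied to $\mathcal D(F)W$,
\[
\E\Bigl[\mathcal D(F)\sum_i\dot V_i(\varphi_i)\Bigr]=-\E\bigl[W\dot{\mathcal D}(F)\bigr]-\E\Bigl[\mathcal D(F)\sum_iV_i(\dot\varphi_i)\Bigr]+o(1).
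\]
By \eqref{e:theta}, $|V_i(\varphi)|\le C\|\varphi\|_\infty d_i/K$ for $\varphi$ supported in $J$. In particular $|W|\le C/K$. Substitute \eqref{e:X} in the first expectation on the right and \eqref{e:b} in the second. Both are then at most $C_\eta\E\Err+o(1)$ in absolute value. This proves \eqref{e:claim}.

Now follow the characteristics. Let $F^\tau(\lambda,y)=F(\lambda,y+\tau v(\lambda))$, so that $\partial_\tau\mathcal D(F^\tau)=\mathcal D(vF_y^\tau)$. For large $N$ all $\Gamma_i(\lambda)$, $\lambda\in J$, lie in a fixed interval $[-1,C]$. Since $|v|$ is bounded below on the support of $F$, there is $\tau_0$, independent of $K$ and $\eta$, with $\mathcal D(F^{\tau_0})=0$. Therefore
\[
\E[\mathcal D(F)^2]=-2\int_0^{\tau_0}\E[\mathcal D(F^\tau)\,\mathcal D(vF^\tau_y)]\,d\tau .
\]
The integrand is bounded, so the lemma follows from \eqref{e:claim} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (ii)]
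By part (i) we may pass to a subsequence along which $(Q_I,x_I,Q,h)$ converges in law to some $(\hat Q_I,\hat x,\hat Q,\hat h)$. The measure $\hat Q_I\le\hat Q$ has mass $s$ and a finite second moment. It has no atoms, because \eqref{e:pos} passes to the limit for every $\eta$. Let $\hat\Gamma(\lambda)=\hat x/2+\int\log|\lambda-\mu|\,\hat Q_I(d\mu)$. We claim that
\begin{equation}\label{e:tba}
\hat Q_I(d\lambda)=\omega(\lambda)\hat\Gamma(\lambda)\,d\lambda\qquad\text{almost surely}.
\end{equation}
As the zeros of $v$ are isolated, it is enough to test this against $0\le\psi\in C_c(\{v\ne0\})$. In what follows we tacitly multiply test functions by a cutoff in $y$ that equals $1$ on the range $[-1,C]$ of the $\Gamma_i$.

Fix $\eps>0$ and choose $R$ so that $h\ge R-1$ has probability less than $\eps$. Lemma \ref{l:transport}, for test functions that do not depend on $y$, shows that on $\{\hat h<R\}$ the measure $\hat Q$ has a density on $\{v\neq0\}$ that is locally bounded by a constant. For $\eta<\eta_0$ we have $0\le\Gamma_I^{\eta_0}-\Gamma_I^\eta\le(k_{\eta_0}-k_\eta)*Q_I$. So we can fix $\eta_0$ such that, for each $\eta<\eta_0$ and large $N$,
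\[
0\le\Gamma^{\eta_0}_I-\Gamma_I^\eta\le\eps\quad\text{on the support of }\psi
\]
with probability at least $1-2\eps$. We may also assume that $k_{\eta_0}*\hat Q_I\le\eps$ there on $\{\hat h<R\}$.

The exponents of adjacent segments add up to that of their union, up to $o(1)$ and the term $r_j/2N$ of the connecting bond. This term is at least $-o(1)$, and at the cuts it tends to zero in probability by \eqref{e:cuts}. In view of \eqref{e:pos}, with probability tending to one on $\{h\le R\}$ we have, on the support of $\psi$,
\[
\Gamma_i\le\Gamma_I^\eta+\eps\quad\text{if }j_i\le|I|,\qquad\Gamma_i\ge\Gamma_I^\eta-\eps\quad\text{if }j_i\ge|I| .
\]
Let $\zeta$ be continuous and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
F^\pm(\lambda,y)=\psi(\lambda)\,\zeta\Bigl(\frac{y-\Gamma_I^{\eta_0}(\lambda)}\eps\mp3\Bigr).
\]
On the events just described, and with constants that depend only on $\psi$,
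\[
X(F^-)-\frac CK\le Q_I(\psi)\le X(F^+)+\frac CK,\qquad\Bigl|Y(F^\pm)-\int\omega\psi\,\Gamma_I^{\eta_0}\,d\lambda\Bigr|\le C\eps .
\]
The functions $F^\pm$ are random, but they belong to a family with a common compact support which is precompact in the uniform norm and independent of $N,K,\eta$. Apply Lemma \ref{l:transport} to a finite net of this family. For suitable $\eta$ and $K$ and all large $N$ we get $|Q_I(\psi)-\int\omega\psi\Gamma_I^{\eta_0}|\le C\eps$ with probability at least $1-4\eps$. Letting $N\to\infty$ and then $\eps\to0$ proves \eqref{e:tba}.

By Lemma \ref{l:uniq}, equation \eqref{e:tba} has only one solution of mass $s$. Since the equation is linear, $(\hat Q_I,\hat x)$ is $s$ times a deterministic pair that depends only on $P$ and $T$. The whole argument applies to $T_L=T_R=T$, where the steady state is the Gibbs measure. Hence this pair is $(\varrho_T,\bar r_T)$.
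\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} (iii)]
We have to exclude that part of the energy is carried by a vanishing fraction of the eigenvalues. A computation under the Gibbs measure gives $\varrho_T(\lambda)=0$ and $\varrho_T(\lambda^2)=T+2P$. By parts (i) and (ii), $N^{-1}\tr L\to0$ in $L^2$. By \eqref{e:theta}, $N^{-1}D^\pm(\mathrm{id})$ is bounded in $L^2$. So \eqref{e:vir} and \eqref{e:weak} give
\[
\av e=\frac PN\av{D^-(\mathrm{id})+D^+(\mathrm{id})}+o(1).
\]
Since $\prod_l|z-\mu_l^\pm|\le(\im z)^{-1}\prod_k|z-\lambda_k|$, we have $N^{-1}D^\pm(\mathrm{id})\le1+w^\pm(\Gamma^\eta)+N^{-1}\log(1/\eta)$.

By part (ii), $\Gamma^\eta$ converges locally uniformly, in probability, to
\[
\Gamma_T^\eta(\lambda)=\frac{\bar r_T}2+\int\log|\lambda+\ii\eta-\mu|\,\varrho_T(d\mu),
\]
and $|\Gamma^\eta(\lambda)|\le C_\eta(h+\log(1+|\lambda|))$. Lemma \ref{l:ends}, with $M=1$ and $R\to\infty$, shows that $\av{w^\pm}\to\sigma$. The second moments of these measures are bounded. Hence $\av{w^\pm(\Gamma^\eta)}\to\sigma(\Gamma_T^\eta)$. As $\eta\to0$ this decreases to $\sigma(\Gamma_T^0)$, which equals $T/2P$ by \eqref{e:tba} with $s=1$. Therefore
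\[
\limsup\av e\le2P\Bigl(1+\frac T{2P}\Bigr)=T+2P .
\]

Let $I=[1,\lfloor sN\rfloor]$ and let $I'$ be its complement. By part (ii) and Fatou's lemma,
\[
\liminf\av{Q_I(\lambda^2)}\ge s(T+2P),\qquad\liminf\av{Q_{I'}(\lambda^2)}\ge(1-s)(T+2P).
\]
Since $Q_I(\lambda^2)+Q_{I'}(\lambda^2)\le e$, it follows that $\av{Q_I(\lambda^2)}\to s(T+2P)$. By \eqref{e:first},
\[
\frac1N\sum_{j\in I}\av{p_j^2}=\av{Q_I(\lambda^2)}-\frac{2P(|I|-1)}N\longrightarrow sT .
\]
The left side is nondecreasing in $s$, so the convergence is uniform on $[0,1]$.
\end{proof}

\section{Scattering coordinates}\label{s:scat}
This section contains the computations that were used above. For the first two lemmas we relabel the segment as $[1,n]$, drop the subscript $I$ and write $b_j=\sqrt{a_j}$. Let $\mathcal A$ be the Toda vector field of the segment without external forces. Then $\mathcal AL=[\mathsf B,L]$, where $\mathsf B$ is antisymmetric and tridiagonal with $\mathsf B_{j+1,j}=b_j/2$. The normalized eigenvectors satisfy $\mathcal A\psi_k=\mathsf B\psi_k$. Using the eigenvalue equation at the two ends, we find
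\begin{equation}\label{e:moser}
\mathcal A\psi_k(1)=-\tfrac12(\lambda_k-p_1)\psi_k(1),\qquad\mathcal A\psi_k(n)=\tfrac12(\lambda_k-p_n)\psi_k(n).
\end{equation}
These are the affine per-capita growth rates mentioned in the introduction.

\begin{lm}\label{l:scat}
The round bracket in \eqref{e:D} equals $\pm\theta_k$ at $\lambda=\lambda_k$. We have $\partial_{p_1}V(f)=-D^-(f)$ and $\partial_{p_n}V(f)=D^+(f)$, and \eqref{e:vir} and \eqref{e:theta} hold. With $w_k=\psi_k(1)^2$,
\[
\partial_{r_1}V(\mathrm{id})=\tfrac12\tr L-p_1-\sum_kw_k(\lambda_k-p_1)\theta_k,
\]
and there is a symmetric formula for $\partial_{r_{n-1}}V(\mathrm{id})$.
\end{lm}
\begin{proof}
Let $\Theta^\pm(\lambda)=\ell/2+\sum_l\log|\lambda-\mu_l^\pm|$. Solving the three-term recurrence for $\psi_k$ from either end, and using $\prod_jb_j=\exp(-\ell/2)$, we get
\[
\theta_k=\Theta^+(\lambda_k)=-\Theta^-(\lambda_k).
\]
The inequality $|\lambda-\mu|\le(1+|\lambda|)(1+|\mu|)$ and interlacing now give \eqref{e:theta}.

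The $\mu_l^-$ are the zeros of $\sum_kw_k/(z-\lambda_k)$. Hence, for every function $g$,
\begin{equation}\label{e:zeros}
\sum_kw_k\,g(\lambda_k)\,(\Theta^-)'(\lambda_k)=\sum_{k,l}w_k\frac{g(\lambda_k)-g(\mu_l^-)}{\lambda_k-\mu_l^-}.
\end{equation}
We have $V(f)=-\sum_k(f\Theta^-)(\lambda_k)$, the function $\Theta^-$ does not depend on $p_1$, and $\partial_{p_1}\lambda_k=w_k$. So \eqref{e:zeros} with $g=f$ gives $\partial_{p_1}V(f)=-D^-(f)$. The other end is symmetric. By \eqref{e:moser}, $\mathcal A\theta_k=\lambda_k-(p_1+p_n)/2$. Adding the two external forces yields \eqref{e:vir}.

Finally, $\partial_{r_1}\lambda_k=-w_k(\lambda_k-p_1)$ and $\partial_{r_1}\Theta^-=1/2$. For $g=\lambda(\lambda-p_1)$ the right side of \eqref{e:zeros} is $\sum_l\mu_l^-=\tr L-p_1$. This gives the last formula.
\end{proof}

\begin{lm}\label{l:res}
Equation \eqref{e:ric} holds. Let $L'$ be the Lax matrix of a segment $[1,n']$ with $n'\ge n$. Then both $|(z-L)^{-1}_{1n}|$ and $|(z-L)^{-1}_{11}-(z-L')^{-1}_{11}|$ are at most
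\[
2\,|\im z|^{-2}(n-1)^{-3/2}\Bigl(\sum_{j<n}a_j\Bigr)^{1/2}.
\]
\end{lm}
\begin{proof}
By \eqref{e:moser}, $\mathcal AG=-\sum_kw_k(\lambda_k-p_1)/(z-\lambda_k)=1-(z-p_1)G$. Together with $\partial_1G=G^2$ and $\partial_NG=G_{1N}^2$, this gives \eqref{e:ric}.

Let $u$ be the first column of $(z-L)^{-1}$. Let $u'$ be either its last column or the first column of $(z-L')^{-1}$. The Wronskian $b_j(u_ju'_{j+1}-u_{j+1}u'_j)$ is constant for $1\le j<n$. By the equation at the first site, it equals $u_1'$ in the first case and $u_1'-u_1$ in the second. Dividing by $b_j$ and summing, we see that its modulus is at most $2\|u\|\|u'\|/\sum_jb_j^{-1}$. Now use $\|u\|,\|u'\|\le|\im z|^{-1}$ and Jensen's inequality.
\end{proof}

Equation \eqref{e:tba} is the dressing relation for the thermal state in \cite{S20}. We need the following uniqueness statement.

\begin{lm}\label{l:uniq}
For each $s>0$ there is at most one pair $(\hat Q,\hat x)$, where $\hat Q$ is a positive measure with mass $s$ and finite second moment and $\hat x\in\R$, such that
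\[
\hat Q(d\lambda)=\omega(\lambda)\Bigl(\frac{\hat x}2+\int\log|\lambda-\mu|\,\hat Q(d\mu)\Bigr)d\lambda .
\]
\end{lm}
\begin{proof}
The density of a solution is at most $C\omega(\lambda)\log(2+|\lambda|)$, so the integrals below converge. Let $\delta$ be the difference of the densities of two solutions. Then $\int\delta=0$, and therefore
\[
\int\frac{\delta(\lambda)^2}{\omega(\lambda)}\,d\lambda=\iint\log|\lambda-\mu|\,\delta(\lambda)\delta(\mu)\,d\lambda\,d\mu\le0,
\]
because the logarithmic kernel is negative definite on functions of integral zero. Thus $\delta=0$, and the two values of $\hat x$ agree as well.
\end{proof}

\section{Discussion}
Theorem \ref{t:main} says that a weakly coupled Toda chain, however long, places almost the entire temperature drop at its contacts. The proof separates two effects. Near the ends, the entropy balance forces the flux of eigenvalues to be thermal at the mean temperature. In the bulk we use no thermalization at all. Each eigenvalue moves at a constant speed in the coordinate $\Gamma$, so that the state of a macroscopic segment is determined by what has passed through the ends.

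As in the food chains of \cite{HN}, the invariant measure is never computed. It is enough that the stationarity relations close into linear equations. Integrability enters through \eqref{e:cons} and \eqref{e:vir}, which have no counterpart for a generic potential.

The result has three limitations. Flatness is obtained only up to an error that vanishes with $\gamma$, and the proof gives no rate. The temperature is averaged over macroscopic segments, and we have no bound on $\av{p_j^2}$ that is uniform in $j$ and $N$. Finally, we use that the ends feel the constant force $P$, since this is what closes the system in Lemma \ref{l:ends}.

\subsubsection*{Future work}
At a fixed coupling the boundary flux need not be thermal. The argument of Lemma \ref{l:transport} suggests that the profile is still flat as soon as this flux has no fluctuations on the time scale $N$. Proving such a law of large numbers appears to be the main remaining step. For the fixed walls used in \cite{DKLS} one would also have to control the slow fluctuations of the pressure.

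\end{document}
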